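\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bJ}{{\mathbb J}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\grK}{{\mathfrak K}}
\newcommand{\grk}{{\mathfrak k}}
\newcommand{\grM}{{\mathfrak M}}
\newcommand{\grS}{{\mathfrak S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\mes}{mes}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Waring's problem in function fields]{On Waring's problem in function fields:\\
a linear bound in every characteristic}
\author{Claude}
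\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11T55, 11P55}
\keywords{Waring's problem, function fields, Hardy-Littlewood method.}

\begin{abstract} Let $\bF_q$ be a finite field of characteristic $p$, and let $G_q(k)$ be the
number of summands required in the strict form of Waring's problem for $k$-th powers in
$\bF_q[t]$. We prove that whenever $p\nmid k$, one has
\[
k\le G_q(k)\le \lceil (4+\log 4)k\rceil +5.
\]
Nothing is assumed about the size of $p$ or $q$, and so the order of magnitude of $G_q(k)$
is determined in all cases. The previous bound valid for every field was $O(k\log k)$. The
same number of variables secures the Hasse principle for diagonal equations over $\bF_q(t)$.
\end{abstract}
\maketitle

\section{Introduction} The number $G(k)$ of summands in Waring's problem has lately been
shown by Chow and Dietmann \cite{CD2026} to have order $k$. Our concern is the
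corresponding question for polynomials over a finite field $\bF_q$ of characteristic $p$.
Given $n\in \bF_q[t]$ and a natural number $P$, we seek a representation
\begin{equation}\label{1.1}
n=x_1^k+x_2^k+\ldots +x_s^k,\qquad x_i\in \bF_q[t],\quad \deg x_i\le P.
\end{equation}
Three conditions are necessary, however large $s$ may be. The degree of $n$ must be at most
$kP$, the coefficient of $t^{kP}$ in $n$ must be a sum of $k$-th powers in $\bF_q$, and $n$
must be congruent to a sum of $k$-th powers modulo each irreducible polynomial. When all
three hold, we call $n$ {\it $P$-admissible}.

\begin{theorem}\label{theorem1.1}
Suppose that $k\ge 2$, that $p\nmid k$, and that
\begin{equation}\label{1.2}
s\ge (4+\log 4)k+5.
\end{equation}
Then, once $P$ is large enough in terms of $q$ and $k$, every $P$-admissible polynomial has
a representation \eqref{1.1}.
\end{theorem}

It is customary to express such results in the following terms (see \cite{LW2010}). Let
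$\bJ_q^k[t]$ be the set of all sums of $k$-th powers in $\bF_q[t]$. A representation
\eqref{1.1} of $n\in \bJ_q^k[t]$ is {\it strict} when $P$ is the least integer for which $n$
is $P$-admissible. This integer is $\lceil (\deg n)/k\rceil$, except that it is larger by one
when $k\mid \deg n$ and the leading coefficient of $n$ is not a sum of $k$-th powers. One
defines $G_q(k)$ to be the least $s$ such that every element of $\bJ_q^k[t]$ of sufficiently
large degree has a strict representation. Since the Frobenius map is additive and injective,
one has $G_q(pk)=G_q(k)$.

\begin{corollary}\label{corollary1.2}
Let $k$ be a natural number, and let $k_0$ be its largest divisor coprime to $p$. Then
\[
k_0\le G_q(k)\le \lceil (4+\log 4)k_0\rceil +5.
\]
In particular, one has $G_q(k)\asymp k_0$, with absolute implied constants.
\end{corollary}

Waring's problem in $\bF_q[t]$ goes back to Paley \cite{Pal1933}, and was treated by the
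circle method for $k<p$ by Kubota \cite{Kub1974}. The best bound hitherto published for
arbitrary $q$ and large $k$ is that of Liu and Wooley \cite{LW2010}, namely
\[
G_q(k)\le Ak\log k+O(k\log \log k),
\]
where $A=1$ for $k<p$ and $A\le 4/3$ in general. Linear bounds are known in special
circumstances. Yamagishi \cite{Yam2016} has one when $k-1$ is a power of $p$. Using
algebraic geometry, Sawin \cite{Saw2024} obtains an asymptotic formula with about $4k$
variables when $p$ and $q$ are large in terms of $k$, and for suitably large fields Hase-Liu
\cite{HL2026} has reduced this number to $2k+1$. These geometric results are stronger than
ours where they apply, but they do not address the growth of $G_q(k)$ for a fixed field. We
note that $4+\log 4=5.386\ldots$, while over the integers Davidson and Wooley \cite{DW2026}
obtain $G(k)\le (6.1918+o(1))k$.\par

Theorem \ref{theorem1.1} places no lower bound on the degree of $n$. It therefore applies
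also to the unrestricted problem, in which the summands may have any degree. Here Liu and
Wooley \cite{LW2007} require $k+1$ summands when $q$ is very large, and
$(\frac43+o(1))k\log k$ summands for general $q$.

\begin{corollary}\label{corollary1.3}
For all $q$ and $k$, every element of $\bJ_q^k[t]$ is a sum of
$\lceil (4+\log 4)k\rceil +5$ $k$-th powers.
\end{corollary}

We record two further applications of the method. Both have antecedents in \cite{LW2010},
where the number of variables has order $k\log k$.

\begin{theorem}\label{theorem1.4}
Suppose that $k\ge 2$, $p\nmid k$ and $s\ge (2+\log 2)k+3$. Then there is a number
$\delta=\delta(k)>0$ such that all but $O_{q,k}(q^{(k-\delta)P})$ of the $P$-admissible
polynomials have a representation \eqref{1.1}.
\end{theorem}

\begin{theorem}\label{theorem1.5}
Suppose that $k\ge 2$ and $p\nmid k$, and that \eqref{1.2} holds. Let $a_1,\ldots ,a_s$ be
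non-zero elements of $\bF_q[t]$. If the equation $a_1x_1^k+\ldots +a_sx_s^k=0$ has a
non-trivial solution in every completion of $\bF_q(t)$, then it has one in $\bF_q[t]$.
\end{theorem}

From Chow and Dietmann we take the idea of counting the large values of a smooth Weyl sum
along the fibres of the maps $\alpha\mapsto \alpha m^k$, and of doing so through a Gram
matrix in the manner of Hal\'asz and Montgomery (see \cite{Mon1971}). They bound each
fibre separately. For this they expand $(x+h)^k$ and apply an estimate of Vinogradov type
to a term of moderate degree. In characteristic $p$ such a term may be absent, for when
$k\equiv 1\pmod{p^l}$ the binomial coefficients $\binom{k}{j}$ vanish for $2\le j<p^l$. We
make no attempt to bound an individual fibre. Instead we show that the fibres at many
different scales cannot all be large at once. Large fibres would generate a branching family
of frequencies, and multiplication by the $k$-th powers of irreducible polynomials mixes this
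family so thoroughly that the associated characters are nearly orthogonal. The mixing is a
consequence of Weil's Riemann hypothesis, and this is the only deep result that we use.\par

The circle method is set up in \S2, where the theorems are reduced to two estimates. A mean
value estimate of classical type is derived in \S3. The mixing argument occupies \S4, and in
\S5 we deduce from it our main estimate for large values. The minor arcs are treated in \S6,
the major arcs in \S7, and the singular series in \S8.\par

We write $\bA=\bF_q[t]$ and $\bK_\infty=\bF_q((1/t))$, with absolute value
$|\alpha|=q^{\deg \alpha}$. A {\it prime} is a monic irreducible polynomial, and $\pi$ and
$\varpi$ always denote primes. The distance from $\alpha$ to $\bA$ is $\|\alpha\|$. We put
$e(\alpha)=\psi(c)$, where $c$ is the coefficient of $t^{-1}$ in $\alpha$ and $\psi$ is a
fixed non-trivial additive character of $\bF_q$. The symbol $\E$ denotes the average over a
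finite set. Unless otherwise indicated, we suppose that $k\ge 2$ and $p\nmid k$.

\section{The Hardy-Littlewood framework} We equip $\bT=\bK_\infty/\bA$ with its Haar
probability measure, which is preserved under multiplication by any non-zero $d\in \bA$. The
kernel of this multiplication is $\bT(d)=d^{-1}\bA/\bA$. When $Q\ge 1$ is a power of $q$, the
ball $\|\alpha\|<1/Q$ has measure $1/Q$, and its indicator function is
$\E_{|x|<Q}\,e(\alpha x)$. Also, one has $e(\alpha)=1$ when $|\alpha|<1/q$. Since $p\nmid k$,
Hensel's lemma shows that a unit modulo $d$ has at most $k^{\omega(d)}$ $k$-th roots, where
$\omega(d)$ is the number of primes dividing $d$. Both $k^{\omega(d)}$ and the number of
divisors of $d$ are $O(|d|^\eps)$. The following fact is well known.

\begin{lemma}\label{lemma2.1}
In a finite field the sums of $k$-th powers form a subfield, and each element of this subfield
has the form $1+y_1^k+\ldots +y_k^k$.
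\end{lemma}

\begin{proof} Let $K_j$ be the set of sums of $j$ $k$-th powers. The set $K_j\setminus\{0\}$
is a union of cosets of the group of non-zero $k$-th powers, and there are at most $k$ such
cosets. The sets $K_j$ increase strictly until they stabilise. Hence $K_k$ is closed under
addition and multiplication, and is a subfield. If it contains $c$, then it contains $c-1$.
\end{proof}

We treat all three theorems by means of the equation
\begin{equation}\label{2.1}
a_1x_1^k+a_2x_2^k+\ldots +a_sx_s^k=n.
\end{equation}
In Theorems \ref{theorem1.1} and \ref{theorem1.4} we have $a_i=1$ and $n$ is $P$-admissible,
and we may take $s$ as small as the hypotheses permit. In Theorem \ref{theorem1.5} we have
$n=0$. We shall prescribe the degree $P_i=P+O(1)$ and the leading coefficient $c_i$ of each
$x_i$. Put $b_i=a_ic_i^k$ and $N=\max_i |b_i|q^{kP_i}$. These data are to be chosen so that
\begin{equation}\label{2.2}
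|b_1t^{kP_1}+\ldots +b_st^{kP_s}-n|<N.
\end{equation}
In Waring's problem, Lemma \ref{lemma2.1} allows us to write the coefficient of $t^{kP}$ in
$n$ as $c_1^k+\ldots +c_l^k$, with $1\le l\le k+1$ and $c_i\ne 0$. We take $P_i=P$ for
$i\le l$, and $P_i=P-1$ and $c_i=1$ for $i>l$. In Theorem \ref{theorem1.5}, a small
perturbation of a non-trivial solution in $\bK_\infty$ supplies non-zero elements $\xi_i$ with
$|\sum a_i\xi_i^k|<\max |a_i\xi_i^k|$. We fix these, and take $c_it^{P_i}$ to be the leading
term of $\xi_it^P$. In both cases \eqref{2.2} holds.\par

Let $L$ be an even integer, sufficiently large in terms of $k$, and put
\[
D=\lfloor P/(L+1)\rfloor \quad \text{and}\quad R=q^D.
\]
We suppose throughout that $P$ is large. Implied constants may depend on $q$, $k$, $s$, $L$,
the $a_i$, the $\xi_i$ and $\eps$, and statements containing $\eps$ hold for every $\eps>0$.
By contrast, the letter $C$ denotes a positive number that depends {\it only on} $k$, though
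it may change from line to line. Thus $R^C$ is a small power of $q^P$ when $L$ is large.\par

For $1\le j\le L$, let $\mathscr P_j$ be the set of primes of degree $D+j$, so that
$\card \mathscr P_j\asymp R/D$. When $S\subseteq \{1,\ldots ,L\}$, let $\mathscr A(S)$ be
the set of products $\prod_{j\in S}\pi_j$ with $\pi_j\in \mathscr P_j$. These products have a
common absolute value $X_S\asymp R^{\card S}$, and $\card \mathscr A(S)\gg X_SR^{-\eps}$. We
define the normalised smooth Weyl sums
\[
f_S(\alpha)=\E_{y\in \mathscr A(S)}\,e(\alpha y^k),
\]
and write $f$ and $X$ for $f_S$ and $X_S$ when $S=\{1,\ldots ,L\}$. Then $X\asymp R^L$ and
$N\asymp (RX)^k$. For disjoint sets $S$ and $S'$, one has
\begin{equation}\label{2.3}
f_{S\cup S'}(\alpha)=\E_{m\in \mathscr A(S)}\,f_{S'}(\alpha m^k).
\end{equation}

\par Let $\mathscr Z_i$ be the set of monic polynomials $z$ with $|z|=q^{P_i}/X$. Their
degree is $D+O(1)$. Put
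\[
F_i(\alpha)=\E_{z\in \mathscr Z_i}\,f(\alpha b_iz^k)\quad \text{and}\quad
\mathscr F(\alpha)=F_1(\alpha)\cdots F_s(\alpha).
\]
By orthogonality, the integral
\begin{equation}\label{2.4}
\int_\bT \mathscr F(\alpha)e(-\alpha n)\dd\alpha
\end{equation}
is the probability that \eqref{2.1} is solved by $x_i=c_iz_iy_i$, with $z_i\in \mathscr Z_i$
and $y_i\in \mathscr A(\{1,\ldots ,L\})$ chosen independently at random. It suffices to show
that it does not vanish.\par

Let $\grM(Q)$ be the set of $\alpha\in \bT$ for which there is a non-zero $d\in \bA$ with
$|d|\le Q$ and $\|d\alpha\|\le Q/N$. Then $\mes \grM(Q)\ll Q^2/N$. Our major arcs are
$\grK=\grM(R^{1/2})$, and the minor arcs are $\grk=\bT\setminus \grK$. In \S6 we prove that
\begin{equation}\label{2.5}
\int_\grk |F_i(\alpha)|^\sigma \dd\alpha \ll N^{-1}R^{-1/5}\qquad
(\sigma\ge (4+\log 4)k+5),
\end{equation}
and in \S\S7 and 8 we prove that, uniformly in $n$, one has
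\begin{equation}\label{2.6}
\int_\grK \mathscr F(\alpha)e(-\alpha n)\dd\alpha \gg N^{-1}\qquad (s\ge 2k+1).
\end{equation}

\par Granted these estimates, H\"older's inequality shows that \eqref{2.4} is positive under
the hypothesis \eqref{1.2}. This gives Theorems \ref{theorem1.1} and \ref{theorem1.5}. For
Theorem \ref{theorem1.4}, note that $\mathscr F$ depends on $n$ only through the coefficient
of $t^{kP}$. Fix this coefficient. If $n$ is $P$-admissible but has no representation, then
by \eqref{2.6} the contribution of $\grk$ to \eqref{2.4} has modulus $\gg N^{-1}$. By Bessel's
inequality and \eqref{2.5} with $\sigma=2s$, the number of such $n$ is
\[
\ll N^2\int_\grk |\mathscr F(\alpha)|^2\dd\alpha \ll NR^{-1/5}.
\]
Theorem \ref{theorem1.4} follows, with $\delta=1/(5L+5)$.\par

For the corollaries, the Frobenius map reduces matters to the case $p\nmid k$, and the case
$k=1$ is trivial. The upper bounds are then contained in Theorem \ref{theorem1.1}. As for the
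lower bound, the $k$-th powers modulo $\varpi$ can lie in a proper subfield only when
$1+(|\varpi|-1)/k\le |\varpi|^{1/2}$, and thus only for finitely many $\varpi$. By Theorem
\ref{theorem1.1}, every multiple of the product of these primes lies in $\bJ_q^k[t]$. When
$s=G_q(k)$, it follows that $\gg q^{kP}$ polynomials have a representation \eqref{1.1}. Hence
$q^{s(P+1)}\gg q^{kP}$, and so $s\ge k$.

\section{An auxiliary mean value estimate} We begin with a version of the simplest estimate
delivered by Vaughan's iterative method \cite{Vau1989}. Sharper estimates are to be found in
\cite{LW2010}, but the proof is short and we include it.

\begin{lemma}\label{lemma3.1}
Let $u$ be a fixed natural number, and put $\Delta_u=k(1-1/k)^u$. Then for every
$S\subseteq \{1,\ldots ,L\}$, one has
\[
\int_\bT |f_S(\alpha)|^{2u}\dd\alpha \ll R^{(k+1)u}X_S^{\Delta_u-k}.
\]
\end{lemma}

\begin{proof} Denote the integral by $I_u(S)$ and put $\sigma_u=k-\Delta_u$. Then
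$\sigma_1=1$ and $\sigma_{u+1}=1+(1-1/k)\sigma_u<u+1$. We use induction on $u$, and for
each $u$ an induction on $\card S$. The case $S=\emptyset$ is trivial, and
$I_1(S)=1/\card \mathscr A(S)$.\par

The number $I_{u+1}(S)$ is the probability that
\[
x^k-y^k=\sum_{i=1}^{2u}(-1)^iz_i^k
\]
for independent random elements $x,y,z_i$ of $\mathscr A(S)$. Suppose first that at least half
of this probability comes from solutions in which $xy$ shares a prime factor with some $z_i$.
Then for some $j\in S$, writing $S'=S\setminus \{j\}$, we find by H\"older's inequality that
\begin{align*}
I_{u+1}(S)&\ll (\card \mathscr P_j)^{-2}\sum_{\pi\in \mathscr P_j}
\int_\bT |f_{S'}(\alpha \pi^k)|^2|f_S(\alpha)|^{2u}\dd\alpha \\
&\le (\card \mathscr P_j)^{-1}I_{u+1}(S')^{1/(u+1)}I_{u+1}(S)^{u/(u+1)}.
\end{align*}
Thus $I_{u+1}(S)\ll (D/R)^{u+1}I_{u+1}(S')\ll R^{-\sigma_{u+1}}I_{u+1}(S')$, and the inner
inductive hypothesis gives the required bound.\par

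Otherwise we may confine attention to solutions with $xy$ coprime to every $z_i$. Partition
$S$ into sets $S'$ and $S''$ with $\card S'=\lceil (\card S)/k\rceil$, so that
$X_{S'}^k\gg X_S$ and $X_{S''}\gg X_S^{1-1/k}/R$. Write $z_i=m_iw_i$ with
$m_i\in \mathscr A(S')$ and $w_i\in \mathscr A(S'')$, and fix the $m_i$. Let $\phi(\alpha)$
be obtained from $f_S(\alpha)$ by deleting the terms not coprime to $m_1\cdots m_{2u}$. By
H\"older's inequality, the probability in question is at most
\[
\int_\bT |\phi(\alpha)|^2\prod_{i=1}^{2u}|f_{S''}(\alpha m_i^k)|\dd\alpha
\le \int_\bT |\phi(\alpha)|^2|f_{S''}(\alpha m^k)|^{2u}\dd\alpha ,
\]
where $m$ is one of the $m_i$. On expanding $|\phi|^2$, we see that only pairs $x,y$ with
$x^k\equiv y^k\pmod{m^k}$ contribute, and that the integral attached to each is at most
$I_u(S'')$. Since $y$ is coprime to $m$ and $|m|^k\gg X_S$, there are $O(1)$ values of $x$
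for each $y$. Hence
\[
I_{u+1}(S)\ll R^\eps X_S^{-1}R^{(k+1)u}\bigl( X_S^{1-1/k}/R\bigr)^{-\sigma_u}
\ll R^{(k+1)(u+1)}X_S^{-\sigma_{u+1}},
\]
and the induction is complete.
\end{proof}

\section{An inequality of large sieve type} Let $\chi$ be a non-principal Dirichlet character
modulo $d$. Its $L$-function is a polynomial of degree less than $\deg d$, and by Weil's
theorem the inverse roots of this polynomial have modulus at most $q^{1/2}$. The sum of
$\chi(\pi)$ over the primes of degree $h$ is therefore $O(q^{h/2}\deg d)$ (see
\cite[Chapter 4]{Ros2002}). In particular, when $\deg d\ll D$ one has
\begin{equation}\label{4.1}
\E_{\pi\in \mathscr P_j}\,\chi(\pi)\ll R^{\eps-1/2}\quad (1\le j\le L),
\end{equation}
and this remains true if one prime is deleted from $\mathscr P_j$. It is a familiar principle
that estimates of this kind make multiplication by primes an expanding operation (compare
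\cite{Chu1989} and \cite{JMV2009}). We use it in the following form.

\begin{lemma}\label{lemma4.1}
Let $U$ be the group of units modulo $d$. Let $\mathscr M$ be a finite non-empty set of
polynomials coprime to $d$, and suppose that $|\E_{m\in \mathscr M}\,\chi(m)|\le \rho$ for
every non-principal character $\chi$ of $U$. Then for every $\phi:U\to \mathbb C$, one has
\[
\E_{v\in U}\bigl| \E_{m\in \mathscr M}\,\phi(vm^k)-\E_{z\in U}\,\phi(vz^k)\bigr|^2
\le \rho^2\,\E_{v\in U}|\phi(v)|^2.
\]
\end{lemma}

\begin{proof} Write $\phi=\sum_\chi c_\chi \chi$. The difference on the left is the sum of
$c_\chi \chi(v)\E_{m}\,\chi^k(m)$ over those $\chi$ for which $\chi^k$ is non-principal. Now
apply Parseval's identity.
\end{proof}

The next lemma is the crux of the paper. It concerns a frequency that is alternately shifted
and multiplied by a random $k$-th power. The shifts may be chosen with full knowledge of the
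earlier multipliers, and are constrained only by the requirement that they be spread over many
values.\par

Let $S_0,S_1,\ldots ,S_l$ be disjoint subsets of $\{1,\ldots ,L\}$ with $\card S_i\ge k$ for
$1\le i\le l$, and put $g=f_{S_0}$ and $Y=X_{S_0}$. For $1\le i\le l$, fix a prime $\varpi_i$
lying in one of the sets $\mathscr P_j$ with $j\in S_i$, and write
\[
\mathscr M_i=\{ m\in \mathscr A(S_i):\varpi_i\nmid m\}\quad \text{and}\quad
\bT_i=\bT(\varpi_i^k).
\]
Suppose that $B_i\ge 1$, and that $w_i$ is a function on $\bT\times \bT_i$ with
\begin{equation}\label{4.2}
0\le w_i(\alpha,\theta)\le 1/B_i\quad \text{and}\quad
\sum_{\theta\in \bT_i}w_i(\alpha,\theta)\le 1.
\end{equation}
We define an operator $W_i$ on functions $\Psi:\bT\to \mathbb R$ by putting
\begin{equation}\label{4.3}
(W_i\Psi)(\alpha)=\sum_{\theta\in \bT_i}w_i(\alpha,\theta)\,
\E_{m\in \mathscr M_i}\Psi((\alpha+\theta)m^k).
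\end{equation}

\begin{lemma}\label{lemma4.2}
Uniformly in $\alpha$, in the primes $\varpi_i$ and in the weights $w_i$, one has
\[
(W_1W_2\cdots W_l|g|)(\alpha)\ll (B_1B_2\cdots B_l)^{-1/2}+R^\eps Y^{-1/4}.
\]
\end{lemma}

\begin{proof} Put $d=(\varpi_1\cdots \varpi_l)^k$, and let $U$ be the group of units modulo
$d$. The sets $S_i$ being disjoint, the primes $\varpi_i$ are distinct, and all elements of
$\mathscr A(S_0)$ and of the sets $\mathscr M_i$ are coprime to $d$.\par

Fix $m_i\in \mathscr M_i$ $(1\le i\le l)$. Given
$\boldsymbol\theta\in \bT_1\times \cdots \times \bT_l$, define
\[
\alpha_1=\alpha,\qquad \alpha_{i+1}=(\alpha_i+\theta_i)m_i^k,\qquad
w(\boldsymbol\theta)=\prod_{i=1}^lw_i(\alpha_i,\theta_i).
\]
Then $\alpha_{l+1}=\alpha(m_1\cdots m_l)^k+\beta(\boldsymbol\theta)$, where
$\beta(\boldsymbol\theta)=\sum_i\theta_i(m_i\cdots m_l)^k$. By the Chinese remainder theorem,
the points $\beta(\boldsymbol\theta)$ are distinct elements of $\bT(d)$. The quantity to be
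estimated is $\E_{\mathbf m}\,\Xi(\mathbf m)$, where
\[
\Xi(\mathbf m)=\sum_{\boldsymbol\theta}w(\boldsymbol\theta)|g(\alpha_{l+1})|.
\]
Choose complex numbers $c(\boldsymbol\theta)$ of modulus $w(\boldsymbol\theta)$ so that
$\Xi(\mathbf m)=\sum c(\boldsymbol\theta)g(\alpha_{l+1})$. We insert the definition of $g$ and
apply Cauchy's inequality to the average over $y$, obtaining
\begin{equation}\label{4.4}
\Xi(\mathbf m)^2\le \sum_{\boldsymbol\theta,\boldsymbol\theta'}c(\boldsymbol\theta)
\overline{c(\boldsymbol\theta')}\,g(\beta(\boldsymbol\theta)-\beta(\boldsymbol\theta')).
\end{equation}

\par For $\gamma\in \bT(d)$, put $g^*(\gamma)=\E_{z\in U}\,e(\gamma z^k)$. If $g$ is replaced by
$g^*$, then the right hand side of \eqref{4.4} becomes
\[
\E_{z\in U}\Bigl| \sum_{\boldsymbol\theta}c(\boldsymbol\theta)
e(\beta(\boldsymbol\theta)z^k)\Bigr|^2\le \frac{k^l}{\card U}\sum_{x\bmod d}
\Bigl| \sum_{\boldsymbol\theta}c(\boldsymbol\theta)e(\beta(\boldsymbol\theta)x)\Bigr|^2
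\ll \sum_{\boldsymbol\theta}w(\boldsymbol\theta)^2.
\]
By \eqref{4.2}, the last sum is at most $(B_1\cdots B_l)^{-1}$. Write
$\Phi_{l+1}=|g-g^*|$, a function on $\bT(d)$. By another application of Cauchy's inequality,
the lemma follows once we have shown that
\begin{equation}\label{4.5}
\E_{\mathbf m}\sum_{\boldsymbol\theta,\boldsymbol\theta'}w(\boldsymbol\theta)
w(\boldsymbol\theta')\Phi_{l+1}(\beta(\boldsymbol\theta)-\beta(\boldsymbol\theta'))
\ll R^\eps Y^{-1/2}.
\end{equation}

\par For $i=l,l-1,\ldots ,1$, define $\Phi_i$ on $\bT(d)$ by
\[
\Phi_i(\gamma)=\max_{\theta\in \bT_i}\E_{m\in \mathscr M_i}\Phi_{i+1}((\gamma+\theta)m^k).
\]
Let $\alpha_i'$ be the points associated with $\boldsymbol\theta'$, and put
$\gamma_i=\alpha_i-\alpha_i'$. Then
\[
\gamma_1=0,\qquad \gamma_{i+1}=(\gamma_i+\theta_i-\theta_i')m_i^k,\qquad
\gamma_{l+1}=\beta(\boldsymbol\theta)-\beta(\boldsymbol\theta').
\]
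The points $\alpha_j$ and $\alpha_j'$ with $j\le i$ do not depend on $m_i$, $\theta_i$ or
$\theta_i'$. Hence \eqref{4.2} gives
\[
\E_{m_i}\sum_{\theta_i,\theta_i'}w_i(\alpha_i,\theta_i)w_i(\alpha_i',\theta_i')
\Phi_{i+1}(\gamma_{i+1})\le \Phi_i(\gamma_i).
\]
Using this for $i=l,l-1,\ldots ,1$ in turn, we see that the left hand side of \eqref{4.5} is at
most $\Phi_1(0)$.\par

For a function $\Phi$ on $\bT(d)$, write
\[
\mathscr N(\Phi)=\max_{\gamma\in \bT(d)}\bigl( \E_{v\in U}|\Phi(\gamma v)|^2\bigr)^{1/2}.
\]
By \eqref{4.1}, Lemma \ref{lemma4.1} applies to $\mathscr A(S_0)$ with
$\rho\ll R^\eps Y^{-1/2}$. On taking $\phi(v)=e(\gamma v)$, we deduce that
\begin{equation}\label{4.6}
\mathscr N(\Phi_{l+1})\ll R^\eps Y^{-1/2}.
\end{equation}
Next, since $\card S_i\ge k$, the same lemma applies to $\mathscr M_i$ with
$\rho\ll R^{\eps-k/2}$. Fix $\gamma\in \bT(d)$, and for $\theta\in \bT_i$ put
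$\phi_\theta(v)=\Phi_{i+1}((\gamma+\theta)v)$. Multiplication by $v\in U$ permutes $\bT_i$,
and so
\[
\Phi_i(\gamma v)=\max_{\theta\in \bT_i}\E_{m\in \mathscr M_i}\phi_\theta(vm^k).
\]
Moreover, one has $\E_{z\in U}\,\phi_\theta(vz^k)\le k^l\,\E_{z\in U}\,\phi_\theta(z)
\le k^l\mathscr N(\Phi_{i+1})$. Consequently,
\[
\Phi_i(\gamma v)\le k^l\mathscr N(\Phi_{i+1})+\Bigl( \sum_{\theta\in \bT_i}
\bigl| \E_{m\in \mathscr M_i}\phi_\theta(vm^k)-\E_{z\in U}\,\phi_\theta(vz^k)\bigr|^2
\Bigr)^{1/2}.
\]
We take the mean square over $v$ and apply Lemma \ref{lemma4.1} to each $\phi_\theta$. Since
$\bT_i$ has $O(R^k)$ elements, this yields
\[
\mathscr N(\Phi_i)\ll (1+\rho R^{k/2})\mathscr N(\Phi_{i+1})\ll R^\eps \mathscr N(\Phi_{i+1}).
\]
Finally, we have $\Phi_1(0)\le \mathscr N(\Phi_1)$ and $l\le L$, and so \eqref{4.5} follows
from \eqref{4.6}.
\end{proof}

\section{An estimate for large values} Throughout this section we put
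\begin{equation}\label{5.1}
u=\lceil k\log 2\rceil +1,\qquad r=2u,\qquad \Delta=\Delta_u,
\end{equation}
and we note that $r\ge \max\{k+1,6\}$. We say that a function $\Psi$ on $\bT$ has
{\it resolution} $K$, where $K$ is a power of $q$, if $\Psi(\alpha+\beta)=\Psi(\alpha)$
whenever $|\beta|<1/K$. Thus $f_S$ has resolution $qX_S^k$. We write
\[
(T_j\Psi)(\alpha)=\E_{\pi\in \mathscr P_j}\Psi(\alpha \pi^k).
\]
Our first task is to split $T_j\Psi$ into pieces, in such a way that the $r$-th moment of a
piece can be large only if shifts of the kind considered in \S4 are plentiful.

\begin{lemma}\label{lemma5.1}
Let $\Psi:\bT\to [0,1]$ have resolution $K\le qX^k$. Then there are $O(D^3)$ functions
$\Psi'$, of resolution $Kq^{k(D+j)}$, with $0\le \Psi'\le T_j\Psi$ and
$T_j\Psi\le X^{-2}+\sum \Psi'$. Associated with each $\Psi'$ are numbers $B$ and $V$ and a set
$\mathscr S\subseteq \mathscr P_j$, satisfying
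\begin{equation}\label{5.2}
1\le V^{r-1}\le B\ll R^k\quad \text{and}\quad \card \mathscr S\ll DV,
\end{equation}
for which the following hold.
\begin{enumerate}
\item[(a)] One has
\[
\int_\bT \Psi'(\alpha)^r\dd\alpha \ll R^{\eps-k}BV^{1-r}\int_\bT \Psi(\alpha)^r\dd\alpha .
\]
\item[(b)] Whenever $\Psi'(\alpha)\ne 0$, there exist $\varpi\in \mathscr S$ and a set
$\Theta\subseteq \bT(\varpi^k)$ of at least $B$ elements such that
\[
\Psi'(\alpha)\le 4\,\E_{\pi\in \mathscr P_j\setminus \{\varpi\}}\Psi((\alpha+\theta)\pi^k)
\quad (\theta\in \Theta).
\]
\end{enumerate}
\end{lemma}

\begin{proof} The set on which $T_j\Psi>X^{-2}$ is covered by $O(D)$ sets of the shape
\[
\Omega=\{ \alpha\in \bT:\mu<(T_j\Psi)(\alpha)\le 2\mu\}.
\]
Fix one of them. Let $\nu_\pi(\alpha)$ be the number of $\theta\in \bT(\pi^k)$ with
$\alpha+\theta\in \Omega$, so that $1\le \nu_\pi(\alpha)\le |\pi|^k$ on $\Omega$. By
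H\"older's inequality, when $\alpha\in \Omega$ we have
\begin{equation}\label{5.3}
(T_j\Psi)(\alpha)^r\le \bigl( \E_\pi \,\nu_\pi(\alpha)^{1/(r-1)}\bigr)^{r-1}\,
\E_\pi \frac{\Psi(\alpha\pi^k)^r}{\nu_\pi(\alpha)}.
\end{equation}
Both $\nu_\pi(\alpha)$ and $\Psi(\alpha\pi^k)$ are invariant under translation by
$\bT(\pi^k)$. On averaging over these translations, we find that
\begin{equation}\label{5.4}
\int_\Omega \frac{\Psi(\alpha\pi^k)^r}{\nu_\pi(\alpha)}\dd\alpha
\le |\pi|^{-k}\int_\bT \Psi(\alpha)^r\dd\alpha .
\end{equation}

\par Call $\pi$ {\it dominant} at $\alpha\in \Omega$ if
$\Psi(\alpha\pi^k)>\frac12\mu\card \mathscr P_j$. At most three primes are dominant at
$\alpha$, and since $r-1\ge k$, they contribute $O(D)$ to the first average on the right of
\eqref{5.3}. Divide the remaining primes into $O(D)$ classes according to the power of two $B$
for which $B\le \nu_\pi(\alpha)<2B$. Let $\mathscr P(\alpha)$ be the class contributing most to
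this average, taking $B$ least in the event of a tie. Let $V$ be the power of two for which the
density of $\mathscr P(\alpha)$ in $\mathscr P_j$ lies in $[1/V,2/V)$. Then
\begin{equation}\label{5.5}
\E_\pi \,\nu_\pi(\alpha)^{1/(r-1)}\ll D\bigl( 1+B^{1/(r-1)}/V\bigr) .
\end{equation}
We partition $\Omega$ into $O(D^2)$ parts according to the values of $B$ and $V$, and take the
functions $\Psi'$ to be the products of $T_j\Psi$ with the indicator functions of these parts.
All of the objects just defined have resolution $Kq^{k(D+j)}$.\par

Observe that when $\varpi$ is not dominant at $\alpha\in \Omega$, and
$\theta\in \bT(\varpi^k)$ satisfies $\alpha+\theta\in \Omega$, then
\begin{equation}\label{5.6}
\E_{\pi\in \mathscr P_j\setminus \{\varpi\}}\Psi((\alpha+\theta)\pi^k)\ge
(T_j\Psi)(\alpha+\theta)-\frac{\Psi(\alpha\varpi^k)}{\card \mathscr P_j}\ge \frac{\mu}{2}
\ge \frac{(T_j\Psi)(\alpha)}{4}.
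\end{equation}

\par Consider a part with $B\ge V^{r-1}$. Then (a) follows from \eqref{5.3}, \eqref{5.4} and
\eqref{5.5}. As $\alpha$ varies over this part, there arise $O(R^{k(L+1)})$ distinct sets
$\mathscr P(\alpha)$. A list of $h$ primes drawn independently at random from $\mathscr P_j$
misses a given one of them with probability at most $e^{-h/V}$. Hence some set $\mathscr S$ of
$O(DV)$ primes meets them all. We take $\varpi\in \mathscr S\cap \mathscr P(\alpha)$, and let
$\Theta$ consist of the $\nu_\varpi(\alpha)\ge B$ points $\theta\in \bT(\varpi^k)$ with
$\alpha+\theta\in \Omega$. Then (b) follows from \eqref{5.6}.\par

For a part with $B<V^{r-1}$, we replace both $B$ and $V$ by $1$. The right hand side of
\eqref{5.5} is $O(D)$, so that (a) again holds. We let $\mathscr S$ consist of any four primes.
One of these is not dominant at $\alpha$, and (b) follows from \eqref{5.6} with
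$\Theta=\{0\}$.
\end{proof}

We now come to our principal estimate. The point is that the loss $R^C$ does not grow with
$L$. We write
\[
\kappa=(4+\log 4)k+4.9.
\]

\begin{theorem}\label{theorem5.2}
Whenever $S\subseteq \{1,\ldots ,L\}$ and $0<\lambda\le 1$, one has
\[
\mes \{ \alpha\in \bT:|f_S(\alpha)|\ge \lambda\} \ll R^CX_S^{-k}\lambda^{-\kappa}.
\]
In particular, for each fixed $\sigma>\kappa$ one has
$\int_\bT |f_S(\alpha)|^\sigma \dd\alpha \ll R^CX_S^{-k}$.
\end{theorem}

\begin{proof} The second assertion follows from the first on integrating over $\lambda$. The
first is trivial for $\lambda<1/X$, so we suppose that $\lambda\ge 1/X$. Put
\[
\Lambda=R/\lambda \quad \text{and}\quad Y_0=\bigl( R^{k+3}\Lambda^{(r-1)/(r-3)}\bigr)^4.
\]
By \eqref{5.1} we have $\Delta<\frac12(k-1)$ and $k\log 4+2\le r<k\log 4+4$. Hence
$8\Delta/(r-3)<4/\log 4<2.9$, and
\[
r+2k+4\Delta \frac{r-1}{r-3}<(k\log 4+4)+2k+2(k-1)+2.9=\kappa .
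\]
It therefore suffices to show that the measure in question is
\begin{equation}\label{5.7}
\ll R^CX_S^{-k}\Lambda^{r+2k}Y_0^\Delta .
\end{equation}
When $X_S<Y_0$, this follows from Lemma \ref{lemma3.1}. Otherwise, choose $S_0\subseteq S$ so
that $Y=X_{S_0}$ satisfies $Y_0\le Y\ll RY_0$. Put $g=f_{S_0}$, and list the elements of
$S\setminus S_0$ as $j(1),\ldots ,j(J)$.\par

By \eqref{2.3}, we have $|f_S|\le T_{j(1)}\cdots T_{j(J)}|g|$. Starting with $\Psi_{J+1}=|g|$,
we apply Lemma \ref{lemma5.1} repeatedly. This produces $O(R^\eps)$ chains
$\Psi_{J+1},\Psi_J,\ldots ,\Psi_1$, in which $\Psi_h$ is one of the pieces of
$T_{j(h)}\Psi_{h+1}$, with associated data $B_h$, $V_h$ and $\mathscr S_h$. Summing over the
chains, we have
\[
|f_S|\le \sum \Psi_1+O(R^\eps X^{-2}).
\]
Thus, when $|f_S(\alpha)|\ge \lambda$, one has $\Psi_1(\alpha)\ge 1/\Lambda$ for some chain.
Fix a chain for which $\sup \Psi_1\ge 1/\Lambda$, and put $\Gamma_h=B_hV_h^{-2}$. By
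\eqref{5.2}, we have
\begin{equation}\label{5.8}
1\le V_h^{r-3}\le \Gamma_h\ll R^k.
\end{equation}
Also $B_hV_h^{1-r}\le \Gamma_h$, so Lemma \ref{lemma5.1}(a) and Lemma \ref{lemma3.1} yield
\begin{equation}\label{5.9}
\mes \{ \alpha:\Psi_1(\alpha)\ge 1/\Lambda\} \le \Lambda^r\int_\bT \Psi_1(\alpha)^r\dd\alpha
\ll R^CX_S^{-k}\Lambda^rY^\Delta \prod_{h=1}^J\Gamma_h.
\end{equation}

\par It remains to bound the product. Consider indices $1\le h_1<\ldots <h_l\le J+1-k$, all
congruent modulo $k$. Put $h_{l+1}=J+1$ and
\[
S_i=\{ j(h):h_i\le h<h_{i+1}\}\quad (1\le i\le l),
\]
so that $\card S_i\ge k$. For each $\alpha$ with $\Psi_{h_i}(\alpha)\ne 0$, select a prime
$\varpi$ and a set $\Theta$ as in Lemma \ref{lemma5.1}(b). Put
$w_{i,\varpi}(\alpha,\theta)=1/\card \Theta$ for this $\varpi$ and for $\theta\in \Theta$, and
put $w_{i,\varpi}(\alpha,\theta)=0$ in all other cases. These weights satisfy \eqref{4.2} with
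$B_{h_i}$ in place of $B_i$. Let $W_{i,\varpi}$ be the corresponding operator \eqref{4.3},
with $\varpi_i=\varpi$. We use Lemma \ref{lemma5.1}(b) for $h=h_i$, and the bound
$\Psi_h\le T_{j(h)}\Psi_{h+1}$ for $h_i<h<h_{i+1}$, to obtain
\[
\Psi_{h_i}\le 4\sum_{\varpi\in \mathscr S_{h_i}}W_{i,\varpi}\Psi_{h_{i+1}}.
\]
The operators here are linear and preserve positivity, and $\sup \Psi_1\le \sup \Psi_{h_1}$. We
may therefore iterate, and apply Lemma \ref{lemma4.2} to each choice of
$\varpi_1,\ldots ,\varpi_l$. Writing $\Gamma=\Gamma_{h_1}\cdots \Gamma_{h_l}$, we infer from
\eqref{5.2} and \eqref{5.8} that
\begin{align}
\frac{1}{\Lambda}&\ll R^\eps V_{h_1}\cdots V_{h_l}
\bigl( (B_{h_1}\cdots B_{h_l})^{-1/2}+Y^{-1/4}\bigr) \notag \\
&\ll R^\eps \bigl( \Gamma^{-1/2}+\Gamma^{1/(r-3)}Y^{-1/4}\bigr) .\label{5.10}
\end{align}

\par We claim that $\Gamma\le (R\Lambda)^2$ for every such set of indices. If not, then by
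passing to a minimal subset for which the claim fails, we may suppose by \eqref{5.8} that
$(R\Lambda)^2<\Gamma\ll R^{k+2}\Lambda^2$. In view of the definition of $Y_0$, the right hand
side of \eqref{5.10} is then $O(R^{\eps-1}/\Lambda)$. This is absurd for large $P$, and the
claim follows.\par

Apart from at most $k-1$ values at the upper end, the indices $h\le J$ fall into at most $k$
sets of the kind just considered. Hence $\prod_h\Gamma_h\ll R^{k^2}(R\Lambda)^{2k}$. We
substitute this bound into \eqref{5.9} and sum over the chains to arrive at \eqref{5.7}.
\end{proof}

\section{The minor arc contribution} In order to deduce \eqref{2.5}, we must supplement
Theorem \ref{theorem5.2} with pointwise bounds that absorb the factor $R^C$. We start with
some standard facts concerning the complete sums
\[
S(d,a)=\E_{x\bmod d}\,e(ax^k/d).
\]
Suppose that $\varpi\nmid a$. The theory of Gauss sums gives
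$|S(\varpi,a)|\le k|\varpi|^{-1/2}$. When $h\ge 2$, the substitution
$x\mapsto x+\varpi^{h-1}y$ shows that the units contribute nothing to $S(\varpi^h,a)$. This sum
is therefore $|\varpi|^{-1}$ for $2\le h\le k$, and $|\varpi|^{-1}S(\varpi^{h-k},a)$ for
$h>k$. By the Chinese remainder theorem, it follows that for all $a$ one has
\begin{equation}\label{6.1}
|S(d,a)|\le k^{\omega(d)}|d/(a,d)|^{-1/k}.
\end{equation}

\begin{lemma}\label{lemma6.1}
Let $y$ be monic and coprime to $d$, let $z$ run over the monic polynomials of degree $Z$, and
put $E=k(Z+\deg y)$. Suppose that $|d|\max\{1,q^E|\beta|\}<q^Z$. Then
\[
\E_z\,e\bigl( (a/d+\beta)(zy)^k\bigr) =\begin{cases} S(d,a)e(\beta t^E),&
\text{when $|\beta|<q^{-E}$},\\ 0,&\text{otherwise}.\end{cases}
\]
\end{lemma}

\begin{proof} Put $l=Z-\deg d$. For monic $x$, let $[x]$ be the class of $x/t^{\deg x}$ in the
multiplicative group of power series in $1/t$ with constant term $1$, taken modulo $t^{-l-1}$.
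This group has order $q^l$, and so raising to the $k$-th power permutes it. The class $[z]$
and the residue of $z$ modulo $d$ are independent and uniformly distributed. The same is
therefore true of $[(zy)^k]$ and the residue of $zy$. Since $q^E|\beta|<q^l$, the value of
$e(\beta w)$ for monic $w$ of degree $E$ depends only on $[w]$. Hence the average in question
is $S(d,a)$ times the average of $e(\beta w)$ over all such $w$. As $|\beta|<1$, the lemma
follows by orthogonality.
\end{proof}

For the rest of this section, let $S_1=\{1,\ldots ,L/2\}$ and $S_2=\{L/2+1,\ldots ,L\}$, and
put $M=X_{S_1}$ and $Y=X_{S_2}$. Then $MY=X$, $M\le Y$ and $M\asymp X^{1/2}$.

\begin{lemma}\label{lemma6.2}
Suppose that $d\ne 0$, $\deg d\ll D$ and $\Upsilon>0$. Then the proportion of pairs
$m,m'\in \mathscr A(S_1)$ for which $h=m^k-m'^k$ satisfies $d\mid h$ and $|h|\le M^k/\Upsilon$
is
\[
\ll R^\eps \bigl( |d|^{-1/k}\Upsilon^{-1}+M^{-1}\bigr) .
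\]
\end{lemma}

\begin{proof} Fix $m'$, and let $\varpi^v$ exactly divide $d$. If $\varpi\nmid m'$, then $m$
lies in one of at most $k$ classes modulo $\varpi^v$. If $\varpi\mid m'$, then
$\varpi\mid m$. When in addition $v>k$, we use the fact that $m'$ is squarefree to see that
$m$ lies in one of at most $k$ classes modulo $\varpi^{v-k+1}$. Thus $m$ is confined to
$O(R^\eps)$ classes to a modulus of absolute value at least $|d|^{1/k}$. Also, since $m$ and
$m'$ are monic of equal degree and $p\nmid k$, we have $|h|=|m-m'|M^{k-1}$, whence
$|m-m'|\le M/\Upsilon$. This leaves $O(R^\eps(1+M|d|^{-1/k}\Upsilon^{-1}))$ choices for $m$.
\end{proof}

Our first pointwise bound is derived from Theorem \ref{theorem5.2} by a spacing argument of the
type introduced by Vinogradov. We put $\tau=1/(40k(\kappa+2))$.

\begin{lemma}\label{lemma6.3}
When $\alpha\notin \grM(X^{1/10})$, one has $|F_i(\alpha)|<X^{-\tau}$.
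\end{lemma}

\begin{proof} Put $\lambda=X^{-\tau}$, and suppose that $|F_i(\alpha)|\ge \lambda$. Then for
some $z\in \mathscr Z_i$, the point $\gamma=\alpha b_iz^k$ satisfies $|f(\gamma)|\ge \lambda$.
By \eqref{2.3}, we have $|f_{S_2}(\gamma m^k)|\ge \lambda/2$ for a proportion at least
$\lambda/2$ of the $m\in \mathscr A(S_1)$. By Theorem \ref{theorem5.2}, the set on which
$|f_{S_2}|\ge \lambda/2$ is a union of $O(R^C\lambda^{-\kappa})$ translates of the ball
$|\beta|<1/(qY^k)$. Cauchy's inequality now shows that $h=m^k-m'^k$ satisfies
\begin{equation}\label{6.2}
\| \gamma h\| <Y^{-k}
\end{equation}
for a proportion $\gg R^{-C}\lambda^{\kappa+2}$ of the pairs $m,m'\in \mathscr A(S_1)$.\par

By Dirichlet's theorem, we may write $\gamma=a/d+\beta$ with $(a,d)=1$, $|d|\le Y^k$ and
$|d\beta|<Y^{-k}$. Put $\Upsilon=\max\{1,X^k|\beta|\}$. Since $|h|\le M^k\le Y^k$, we have
$|\beta h|<1/|d|$. Thus \eqref{6.2} implies that $\|ah/d\|<1/|d|$, so that $d\mid h$, and then
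that $|\beta h|<Y^{-k}$, so that $|h|\le M^k/\Upsilon$. Lemma \ref{lemma6.2} therefore gives
\[
X^{-1/(40k)}=\lambda^{\kappa+2}\ll R^C\bigl( (|d|\Upsilon)^{-1/k}+X^{-1/2}\bigr) .
\]
As $L$ is large in terms of $k$, we conclude that $|d|\Upsilon\le X^{1/20}$. With
$d_1=db_iz^k$, it follows that both $|d_1|$ and $N\|d_1\alpha\|$ are $O(R^kX^{1/20})$. Hence
$\alpha\in \grM(X^{1/10})$.
\end{proof}

The second bound is an analogue of \cite[Lemma 7.2]{VW1991}.

\begin{lemma}\label{lemma6.4}
Suppose that $\alpha=a/d+\beta$ with $(a,d)=1$, and that $H=|d|\max\{1,N|\beta|\}$ satisfies
$H\le X^{1/10}$. Then $F_i(\alpha)\ll R^\eps H^{-1/(2k)}$.
\end{lemma}

\begin{proof} Put $\Upsilon=\max\{1,N|\beta|\}$. The function $F_i(\alpha)$ is the average of
$e(\alpha b_im^kw^k)$, where $m\in \mathscr A(S_1)$ and $w=zy$ with $z\in \mathscr Z_i$ and
$y\in \mathscr A(S_2)$. The polynomials $w$ are monic of a fixed degree $Z$, where
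$q^Z=q^{P_i}/M\ge X^{1/2}$. Each has $O(1)$ prime factors of degree exceeding $D$, and so
occurs with probability $O(R^\eps q^{-Z})$. Thus, by Cauchy's inequality,
\[
|F_i(\alpha)|^2\ll R^\eps \,\E_{m,m'}\bigl| \E_w\,e(\alpha b_ihw^k)\bigr| ,
\]
where $h=m^k-m'^k$ and $w$ now runs over all monic polynomials of degree $Z$. Since
$q^{kZ}|b_ih|\le N$, Lemma \ref{lemma6.1} applies to the inner average, with $y=1$. It shows
that this average vanishes unless $|h|\ll M^k/\Upsilon$, and by \eqref{6.1} it is always
$O(R^\eps |d|^{-1/k}|(d,h)|^{1/k})$. We sum over the possible values $d_0$ of $(d,h)$, and
deduce from Lemma \ref{lemma6.2} that
\[
|F_i(\alpha)|^2\ll R^\eps |d|^{-1/k}\sum_{d_0\mid d}|d_0|^{1/k}
\bigl( |d_0|^{-1/k}\Upsilon^{-1}+M^{-1}\bigr) \ll R^\eps H^{-1/k}.\qedhere
\]
\end{proof}

We can now establish \eqref{2.5}. Since $|F_i|\le 1$, we may take $\sigma=\kappa+\frac1{10}$.
By H\"older's inequality, the moment of $F_i$ of order $\kappa+\frac1{20}$ is at most that of
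$f$. Hence Lemma \ref{lemma6.3} and Theorem \ref{theorem5.2} give
\[
\int_{\bT\setminus \grM(X^{1/10})}|F_i(\alpha)|^\sigma \dd\alpha \ll X^{-\tau/20}R^CX^{-k}
\ll N^{-1}R^{-1},
\]
provided that $L$ is large enough in terms of $k$. The remaining arcs are pruned by a dyadic
dissection according to height, as in the proof of \cite[Lemma 3.2]{BW2024}. Each
$\alpha\in \grM(X^{1/10})\setminus \grK$ has an approximation of the kind required in Lemma
\ref{lemma6.4}, with $R^{1/2}<H\le X^{1/10}$. The points with $Q<H\le 2Q$ lie in $\grM(2Q)$.
Since $\sigma>5k$, their contribution is
\[
\ll R^\eps Q^{2-\sigma/(2k)}N^{-1}\ll R^\eps Q^{-1/2}N^{-1}.
\]
The sum of these bounds over $Q=2^jR^{1/2}$ $(j\ge 0)$ is $O(N^{-1}R^{-1/5})$, and \eqref{2.5}
follows.

\section{The major arc contribution} The set $\grK$ is the union of the arcs
\[
\{ a/d+\beta:|d\beta|\le R^{1/2}/N\},
\]
where $d$ is monic, $|d|\le R^{1/2}$, and $a$ runs over the units modulo $d$. Distinct centres
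are at distance at least $1/R$, so the arcs are disjoint. Each of these polynomials $d$ is
coprime to every $y\in \mathscr A(\{1,\ldots ,L\})$, and the elements of $\mathscr Z_i$ have
degree $D+O(1)$. We may therefore apply Lemma \ref{lemma6.1} for each fixed $y$, with $ab_i$
and $\beta b_i$ in place of $a$ and $\beta$. Note that $S(d,ab_i)=S(d,aa_i)$. We find that on
these arcs
\[
F_i(a/d+\beta)=S(d,aa_i)e(\beta b_it^{kP_i})
\]
when $|\beta b_i|<q^{-kP_i}$, and that $F_i(a/d+\beta)=0$ otherwise.\par

It follows that $\mathscr F(a/d+\beta)$ vanishes outside the ball $|\beta|<1/N$. This ball lies
within the arc, and has measure $1/N$. Moreover, the condition \eqref{2.2} ensures that on it
one has
\[
e\bigl( \beta(b_1t^{kP_1}+\ldots +b_st^{kP_s}-n)\bigr) =1.
\]
We thus obtain the exact formula
\begin{equation}\label{7.1}
\int_\grK \mathscr F(\alpha)e(-\alpha n)\dd\alpha =N^{-1}
\sum_{\substack{d\text{ monic}\\ |d|\le R^{1/2}}}A_n(d),
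\end{equation}
in which
\[
A_n(d)=\sum_{\substack{a\bmod d\\ (a,d)=1}}S(d,aa_1)\cdots S(d,aa_s)e(-an/d).
\]
The substitution $a\mapsto -a$ shows that $A_n(d)$ is real.

\section{The singular series} It remains to bound the sum in \eqref{7.1} from below. We suppose
that $s\ge 2k+1$. By \eqref{6.1}, uniformly in $n$ we have
\begin{equation}\label{8.1}
A_n(d)\ll |d|^{1-s/k+\eps}\ll |d|^{-1-1/(2k)}.
\end{equation}
The series $\grS(n)=\sum_dA_n(d)$, taken over all monic $d$, is therefore absolutely
convergent, and differs from the sum in \eqref{7.1} by $O(R^{-1/(4k)})$.

\begin{lemma}\label{lemma8.1}
In each of the situations described in \S2, one has $\grS(n)\gg 1$.
\end{lemma}

\begin{proof} By the Chinese remainder theorem, the function $A_n(d)$ is multiplicative. Thus
$\grS(n)=\prod_\varpi \mu_\varpi$, where $\mu_\varpi=\sum_{h\ge 0}A_n(\varpi^h)$. By
orthogonality, we have
\[
\mu_\varpi=\lim_{h\to \infty}|\varpi|^{h(1-s)}M_n(\varpi^h),
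\]
where $M_n(\varpi^h)$ is the number of solutions of \eqref{2.1} modulo $\varpi^h$. It follows
from \eqref{8.1} that $\mu_\varpi=1+O(|\varpi|^{-1-1/(2k)})$. The product of these factors over
all primes outside a fixed finite set is consequently at least $\frac12$, and it suffices to
bound each single factor from below independently of $n$.\par

In Waring's problem, the polynomial $n$ is a sum of $k$-th powers modulo $\varpi$. By Lemma
\ref{lemma2.1}, there is a solution modulo $\varpi$ with $x_1=1$. We may lift $x_2,\ldots ,x_s$
arbitrarily to residues modulo $\varpi^h$, and then solve for $x_1$ by Hensel's lemma. Hence
$M_n(\varpi^h)\ge |\varpi|^{(h-1)(s-1)}$, and $\mu_\varpi\ge |\varpi|^{1-s}$. In Theorem
\ref{theorem1.5} we are given a non-trivial $\varpi$-adic solution, which we may scale to be
integral. It is non-singular because $p\nmid k$. Hensel's lemma then gives
$M_0(\varpi^h)\gg_\varpi |\varpi|^{h(s-1)}$, and so $\mu_\varpi>0$.
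\end{proof}

On combining Lemma \ref{lemma8.1} with \eqref{7.1}, we obtain \eqref{2.6}. Together with
\eqref{2.5}, this completes the proofs of all of the results stated in \S1.

\end{document}
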